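\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\id}{\mathrm{id}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Graham's rearrangement problem in all groups: two-sided orderings and their number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every sufficiently large finite set of non-identity elements of an arbitrary group has an ordering in which no proper nonempty interval has trivial product. This confirms Alspach's strengthening of Graham's rearrangement conjecture for all large sets, and for all large primes. We also determine the minimum number of such orderings of an $n$-element set up to a factor $e^{o(n)}$, both over all groups and in each $\F_p$. The main tool is a self-avoiding random walk guided by martingale weights.
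\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main results}
Let $A$ be a finite set of non-identity elements of a group. An ordering $a_1,\ldots,a_n$ of $A$ is \emph{valid} if the products $a_1,\ a_1a_2,\ \ldots,\ a_1\cdots a_n$ are distinct. It is \emph{two-sided valid} if it has the stronger property that $a_i\cdots a_j\neq\id$ whenever $i\leqslant j$ and $(i,j)\neq(1,n)$. The first part of the following conjecture is due to Graham \cite{graham} and the second to Alspach (see \cite{BH}).

\begin{conjecture}\label{conj:main}
For $p$ prime, every subset of $\F_p\setminus\{0\}$ has a valid ordering. For every $k$, every subset of $(\mathbb{Z}/k\mathbb{Z})\setminus\{0\}$ with non-zero sum has a two-sided valid ordering.
\end{conjecture}

Improving on \cite{kravitz}, Bedert and Kravitz \cite{BK} found two-sided valid orderings in $\F_p$ for $|A|\leqslant e^{c(\log p)^{1/4}}$, and Costa and Della Fiore \cite{CDF} raised the exponent to $1/3$. At the other extreme, M\"uyesser and Pokrovskiy \cite{MP} treated sets that fill almost all of a finite group $G$. Bedert, Buci\'c, Kravitz, Montgomery and M\"uyesser \cite{BBKMM} found valid orderings for $|A|\geqslant|G|^{1-c}$. Pham and Sauermann \cite{PS} then closed the gap and settled Graham's conjecture for large primes. Kuang and Wang \cite{KW1} and Nguyen, Tran and Vu \cite{NTV} proved that all large subsets of finite abelian groups have valid orderings. The strongest result so far, by Kuang and Wang \cite{KW2}, extends this to all finite groups.

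These last theorems are one-sided. Kuang and Wang obtain two-sided orderings under the extra hypothesis that the image of $A$ in an abelian quotient contains a dissociated set of size $C(\log n)^2/\log\log n$. (In abelian groups one can also pass from one-sided to two-sided orderings by adjoining $-\sum_{a\in A}a$, but only if this element is not already in $A$.) We prove the two-sided statement with no hypothesis on the group or on the structure of the set.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that every finite set of at least $n_0$ non-identity elements of any group, finite or infinite, has a two-sided valid ordering.
\end{theorem}

Using \cite{BK} for sets of size less than $n_0$, we deduce that \emph{for all large primes $p$, every subset of $\F_p\setminus\{0\}$ has a two-sided valid ordering}. Some lower bound on the size is necessary in Theorem \ref{thm:main}. Indeed, the five non-identity elements of $S_3$ have odd product in every order, so a two-sided valid ordering would be a sequencing of $S_3$, and there is none \cite{gordon}.

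Bedert and Kravitz \cite[Section 7]{BK} also asked for the minimum number of two-sided valid orderings in terms of $|A|$ and $p$. We answer this to exponential order. For $0\leqslant x\leqslant1$, let
$$\psi(x):=-\int_0^1\log(1-xu)\,du.$$
This function is continuous and increases from $\psi(0)=0$ to $\psi(1)=1$.

\begin{theorem}\label{thm:count}
The following hold uniformly as $n\to\infty$.
\begin{enumerate}[(i)]
\item Every set of $n$ non-identity elements of a group has at least $n!\,e^{-n-o(n)}$ two-sided valid orderings.
\item For every prime $p>n$, the minimum number of two-sided valid orderings of an $n$-element subset of $\F_p\setminus\{0\}$ is $n!\,e^{-\psi(n/p)n+o(n)}$.
\end{enumerate}
\end{theorem}

Part (i) implies Theorem \ref{thm:main}, and the case $n=p-1$ of (ii) shows that it is sharp. The proofs are self-contained apart from standard probabilistic inequalities and one lemma of Montgomery on bipartite graphs. They say nothing about sets of size less than $n_0$, so Conjecture \ref{conj:main} remains open for small sets.

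\subsection{Proof sketch and organization}
As in \cite{BFMPY,BBKMM}, we view an ordering as a walk in a Cayley graph. The argument has four steps.

The first step is a dichotomy. Either a uniformly random ordering works with probability at least $1/4$, or $A$ contains many disjoint short words with the same product. Related estimates for random products appear in \cite{KW2}.

The second step is the main new ingredient. We grow a self-avoiding walk at random, and after each move we divide the weight of every surviving element and vertex by its probability of surviving that move. The weights are martingales, so weighted counts of available moves stay close to their initial values, whatever the group. Similar reweighting is used in online edge colouring \cite{BSVW}. Our walk uses all but $O(n^{0.99})$ of the elements offered to it. Paths using all but $o(n)$ elements were found by Wilson \cite{wilson}, but we need the power saving, as well as control of the unused vertices.

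The third step absorbs the leftover elements. Words with the same product are interchangeable, and we exploit this by adapting the pair absorbers of \cite{BBKMM} and Montgomery's distributive absorption \cite{montgomery}. The very last element is attached to the front of the walk, which gives two-sidedness.

The fourth step treats sets that nearly fill a subgroup. Here vertices must be absorbed too, and we use gadgets in the spirit of \cite{MP}.

These steps occupy Sections \ref{sec:structure}--\ref{sec:dense}. Section \ref{sec:upper} proves the upper bound in Theorem \ref{thm:count}, and Section \ref{sec:remarks} lists some open problems.

\section{Notation and parameters}
Throughout, $A$ is a set of $n$ non-identity elements of a group $G$, and $n$ is large. Implied constants are absolute.
\begin{itemize}
\item We call a group element a \emph{letter} when it serves as a step and a \emph{vertex} when it serves as a position. A \emph{word} is a sequence of letters. \emph{Reading} $a_1,\ldots,a_k$ from $x$ means visiting $x,xa_1,\ldots,xa_1\cdots a_k$. This walk is a \emph{rainbow path} if its letters are distinct and its vertices are distinct. An ordering is two-sided valid exactly when the vertices it visits are distinct, except possibly for the first and last.
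\item For a word $\tau$ and an interval $I$ of positions, $\tau_I$ is the product of the letters in these positions. The last letter of $\tau$ is $\tau^*$. We write $[k]:=\{1,\ldots,k\}$.
\item For a set $S$ of size $d$, let $\mu_S$ be the uniform distribution on $S$, let $\mu_S^{*k}$ be the distribution of a product of $k$ independent samples, and put
$$\nu_S:=\frac1L\sum_{k=2}^{L+1}\mu_S^{*k},\qquad\text{where }L:=\lceil d^{0.12}\rceil.$$
Note that $\|\nu_S\|_\infty\leqslant1/d$.
\item We fix $J:=3^{1000}$ and $\Delta:=100J+1$.
\end{itemize}

\section{Structure theorem}\label{sec:structure}

\begin{definition}
Let $g\neq\id$ and $j\geqslant2$. A \emph{$g$-family of length $j$} is a set of words of length $j$ over $A$, each with product $g$, such that:
\begin{itemize}
\item no letter occurs twice, in the same word or in different words;
\item for each proper nonempty interval $I\subset[j]$, the map $\tau\mapsto\tau_I$ is injective and never takes the value $\id$.
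\end{itemize}
\end{definition}

\begin{theorem}\label{thm:structure}
Either at least $n!/4$ orderings of $A$ are two-sided valid, or for some $g\neq\id$ there is a $g$-family of length at most $J$ with $\lfloor n^{0.993}\rfloor$ words.
\end{theorem}

Put $\rho_k:=\|\mu_A^{*k}\|_\infty$. This sequence is non-increasing, and $\rho_1=1/n$. If $\rho_{3k}\leqslant n^{-0.005}\rho_k$ for all $k\in\{1,3,\ldots,3^{999}\}$, then $\rho_3\leqslant n^{-1.005}$ and $\rho_J\leqslant n^{-6}$. The theorem therefore follows from the next two lemmas.

\begin{lemma}
If $k\leqslant J/3$ and $\rho_{3k}>n^{-0.005}\rho_k$, then for some $g\neq\id$ there is a $g$-family of length $j:=3k-1$ with $\lfloor n^{0.993}\rfloor$ words.
\end{lemma}

\begin{proof}
Let $a_1,\ldots,a_{3k}$ be independent uniform elements of $A$, and let $x$ be a most likely value of their product. Fix $i<i'\leqslant j$. The other $3k-2$ positions form at most three intervals, one of which has length at least $k$. So the probability that the product is $x$ and $a_i=a_{i'}$ is at most $\rho_k/n=o(\rho_{3k})$. The same bound holds for the probability that the product is $x$ and $a_1\cdots a_j=\id$. By fixing a suitable value of $a_{3k}$, we find $g\neq\id$ such that the event $\mathcal E$ that $\tau=(a_1,\ldots,a_j)$ has distinct letters and product $g$ satisfies $\PP(\mathcal E)\geqslant\rho_{3k}/2$.

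Let $I\subset[j]$ be a proper nonempty interval, and let $I'$ be the longest interval in its complement. One of $I,I'$ has length at least $k$. Hence, for every $y$,
$$\PP(\tau_I=y\mid\mathcal E)\leqslant\frac{\rho_{|I|}\rho_{|I'|}}{\PP(\mathcal E)}\leqslant\frac{2\rho_k}{n\rho_{3k}}\leqslant2n^{-0.995}.$$
Now build the family one word at a time. Each stage forbids $O(n^{0.993})$ values of each $\tau_I$ (including for singletons $I$), so a random word conditioned on $\mathcal E$ is acceptable with probability $1-o(1)$.
\end{proof}

\begin{lemma}
If $\rho_3\leqslant n^{-1.005}$ and $\rho_J\leqslant n^{-6}$, then at least $n!/4$ orderings of $A$ are two-sided valid.
\end{lemma}

\begin{proof}
Fix a constant $Q\geqslant6J$ with $\sum_{i\geqslant1}(i+1)\binom{i+Q}{Q}^{-1/2}<1/20$; this is possible by dominated convergence. Order $A$ uniformly at random, and call an interval \emph{bad} if its product is $\id$. No interval of length $1$ is bad.

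Suppose that $A$ contains exactly $\lambda n/2$ two-element sets $\{a,a^{-1}\}$, so that $\lambda\leqslant1$. Any $r$ given such sets all occupy adjacent positions with probability $2^r(n-r)!/n!$. By the Bonferroni inequalities, no interval of length $2$ is bad with probability at least $1-\lambda+\lambda^2/2-\lambda^3/6-o(1)\geqslant1/3-o(1)$. The expected number of bad intervals with length between $3$ and $Q$ is $O(n\rho_3)=o(1)$.

Now consider one of the $i+1$ intervals of length $n-i\geqslant Q$, where $i\geqslant1$. Reveal all but its last $Q$ letters. These last letters form a uniformly random word $\tau$ of $Q$ distinct letters from the set $P$ of $i+Q$ unrevealed letters. Let $\tau'$ be a copy of $\tau$ that is independent of it given $P$. By Cauchy--Schwarz, the interval is bad with probability at most $\PP(\tau_{[Q]}=\tau'_{[Q]})^{1/2}$.

Let $k$ be the number of letters shared by $\tau$ and $\tau'$. Given only which positions of the two words agree, their distinct letters form a uniform sample without replacement from $A$. There are three cases.
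\begin{itemize}
\item We have $k=Q$ with probability $\binom{i+Q}{Q}^{-1}$.
\item We have $6\leqslant k<Q$ with probability $O(i^{-6})$. Then some letter occurs only once, so the products agree with conditional probability at most $2/n$.
\item If $k\leqslant5$, then $\tau$ has $J$ consecutive unshared letters, so the products agree with conditional probability at most $2\rho_J$.
\end{itemize}
Thus the interval is bad with probability at most $\binom{i+Q}{Q}^{-1/2}+O(i^{-3}n^{-1/2}+n^{-3})$. Summing over all such intervals gives at most $1/20+o(1)$, and $1/3-1/20>1/4$.
\end{proof}

We also need to know that random products spread out unless a subgroup prevents it.

\begin{lemma}\label{lem:escape}
Let $S\subseteq G$ have large size $d$. Either $\|\nu_S\|_\infty\leqslant2d^{-1.01}$, or there is a finite subgroup $H$ with $|S\setminus H|\leqslant2d^{0.96}$ and $\|\nu_S\|_\infty\leqslant1/|H|+2d^{-1.01}$.
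\end{lemma}

\begin{proof}
Drop the subscripts, and write $(x\nu)(y):=\nu(x^{-1}y)$. We have
\begin{equation}\label{eq:invariance}
\nu\leqslant\mu*\nu+d^{-1.12}\quad\text{pointwise},\qquad\|\mu*f\|_\infty\leqslant d^{-1/2}\|f\|_2\quad\text{for all }f.
\end{equation}
If $\|\nu\|_2\leqslant d^{-0.51}$, this gives the first alternative, so assume otherwise. Since
$$\E_{a\in S}\|a\nu-\nu\|_2^2=2\langle\nu-\mu*\nu,\nu\rangle\leqslant2d^{-1.12},$$
the set $S'$ of $a\in S$ with $\|a\nu-\nu\|_2\leqslant d^{-0.54}$ omits at most $2d^{0.96}$ elements of $S$.

Put $D:=S'\cup S'^{-1}\cup\{\id\}$ and $r:=\lfloor d^{0.03}\rfloor$. Every $x\in D^r$ has $\|x\nu-\nu\|_2\leqslant d^{-0.51}$, and hence $\langle x\nu,\nu\rangle\geqslant d^{-1.02}/2$. As $\sum_x\langle x\nu,\nu\rangle=1$, we get $|D^r|\leqslant2d^{1.02}$. If $D^r\neq D^{r-1}$, pick $x_i\in D^i\setminus D^{i-1}$ for $i\leqslant r$. The sets $x_3D,x_6D,\ldots$ are disjoint, which gives the contradiction $|D^r|\gg d^{1.03}$. So $H:=D^r$ is a subgroup. The function $\E_{x\in H}\,x\nu$ is bounded by $1/|H|$ and lies within $d^{-0.51}$ of $\nu$ in $\ell^2$, and \eqref{eq:invariance} finishes the proof.
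\end{proof}

\section{A weighted self-avoiding walk}\label{sec:walk}
In this section $S$ is a set of $d$ non-identity elements of $G$, with $d$ large, and $T\leqslant d-d^{0.99}$. We are given \emph{patterns} $B_1,\ldots,B_T\subseteq G$ of size at most $\Delta$, each containing $\id$, and \emph{exits} $g_t\in B_t$. Step $t$ is \emph{plain} if $B_t=\{\id\}$.

A \emph{run} of length $t$ from $x_0$ is a sequence of distinct letters $c_1,\ldots,c_t\in S$ such that, with $x_i:=x_{i-1}c_ig_i$, the sets
$$\{x_0\},\quad x_0c_1B_1,\quad\ldots,\quad x_{t-1}c_tB_t$$
are pairwise disjoint. The vertices in these sets are \emph{occupied}. When all steps are plain, a run is just a rainbow path.

\begin{proposition}\label{prop:walk}
Let $x_0=\id$, and suppose that step $t$ is plain unless $t\leqslant d^{0.993}$ or $t=\lfloor d/2\rfloor$. Let $0\leqslant\beta_t\leqslant1-1/\log d$ be such that every run of length $t\leqslant T$ satisfies
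$$\sum_{i<t}\nu_S(x_i^{-1}y)\leqslant\beta_t\quad\text{for all }y\in G.$$
Fix at most $d^3$ families $(y_i,M_i)_{i\in I}$. In each family, $|I|\leqslant d$, the $y_i\in G$ are distinct, the sets $M_i\subseteq G$ have size at most $\Delta$, and no element lies in more than $\Delta$ of them. Then at least
\begin{equation}\label{eq:runs}
e^{-o(d)}\prod_{0\leqslant t<T}(d-t)(1-\beta_t)
\end{equation}
runs of length $T$ have the following property: for each family and each $x\in G$, the set $\{y_i\}\cup xM_i$ is entirely unoccupied for at least $(|I|-d^{2/3})/(2\log d)^{\Delta+1}$ indices $i$.
\end{proposition}

\begin{proposition}\label{prop:densewalk}
Suppose that $|G|\leqslant(1+4/\log d)d$, and let $x_0\in V\subseteq G$ with $|V|=d$. Then the number of rainbow paths of length $T$ from $x_0$ with letters in $S$ and vertices in $V$ is at least \eqref{eq:runs} with $\beta_t=t/d$.
\end{proposition}

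For Proposition \ref{prop:densewalk} we first correct the degrees.

\begin{lemma}\label{lem:regular}
In the setting of Proposition \ref{prop:densewalk}, the triples $(x,c,xc)\in V\times S\times V$ can be given weights $\phi(x,c)=1+O(1/\log d)$ so that, in each of the three coordinates, each value has total weight exactly $d$.
\end{lemma}

\begin{proof}
Put $\xi:=4/\log d$. The triples form a tripartite hypergraph in which every degree lies between $(1-\xi)d$ and $d$, and two triples agree in at most one coordinate. Let $\mathcal U$ be the space of real functions $u$ on $V\sqcup S\sqcup V$ that have the same sum $\sigma(u)$ on all three parts. Give each triple the sum of the values of $u$ on its coordinates, and let $Mu\in\mathcal U$ be the resulting vector of weighted degrees. Then
$$\|Mu-du-2\sigma(u)\|_\infty\leqslant3\xi d\|u\|_\infty.$$
The function $v:=du+2\sigma(u)$ has $\sigma(v)=3d\sigma(u)$, so $d\|u\|_\infty\leqslant\frac53\|v\|_\infty$. Hence $\|Mu\|_\infty\geqslant d\|u\|_\infty/2$, and $M$ is invertible on $\mathcal U$. Solve $Mu=d-\deg$, so that $\|u\|_\infty\leqslant2\xi$, and add $1$ to the weight of each triple.
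\end{proof}

We prove the two propositions together. In the \emph{first setting} (Proposition \ref{prop:walk}), put $V:=G$, $\phi\equiv1$ and $m:=\lfloor d^{0.993}\rfloor$. In the \emph{second setting} (Proposition \ref{prop:densewalk}), all steps are plain, $m:=0$, and $\phi$ comes from Lemma \ref{lem:regular}, with $\phi(x,c):=0$ if $xc\notin V$. In both settings $\sum_c\phi(x,c)=d$ for all $x\in V$. Terms with coefficient zero are omitted from all sums below.

\subsection{The process}
An \emph{item} is a letter of $S$ or a vertex of $V$. A letter and a vertex are different items even if they are equal as group elements. Call $u\neq\id$ \emph{frequent} if $u\in B_t^{-1}B_t$ for more than $d^{1/2}$ values of $t$. There are $O(d^{1/2})$ frequent elements.

At time $0$, the vertex $x_0$ and the frequent letters have weight $w_0=0$, and all other items have weight $w_0=1$. For a set $K$ of items, write $w_t(K):=\prod_{z\in K}w_t(z)$. At step $t$, put $E_t(c):=\{c\}\cup x_{t-1}cB_t$, and choose $c_t=c$ with probability
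$$\phi(x_{t-1},c)\,w_{t-1}(E_t(c))/Z_t,$$
where $Z_t$ is the normalizing constant. Let $\cF_t$ be the history up to time $t$, and let $p_t(z):=\PP(z\in E_t(c_t)\mid\cF_{t-1})$. Set
$$w_t(z):=0\ \text{ if }z\in E_t(c_t),\qquad w_t(z):=\frac{w_{t-1}(z)}{1-p_t(z)}\ \text{ otherwise}.$$
The chosen letters form a run. Put $r_t(z):=p_t(z)/w_{t-1}(z)$, or $0$ if $w_{t-1}(z)=0$. As long as $w_t(z)\neq0$, we have
\begin{equation}\label{eq:clock}
1/w_t(z)=1-r_1(z)-\cdots-r_t(z).
\end{equation}

Given an item $z$ and $x\in V$, at most one letter $c\in S$ satisfies $z\in\{c,xc\}$. If there is one, put $f_0^z(x):=\phi(x,c)$ and let $z^x$ be the other item of $\{c,xc\}$. If not, put $f_0^z(x):=0$. Define
$$f_{k+1}^z(x):=\frac1d\sum_c\phi(x,c)f_k^z(xc).$$
All of these functions take values in $[0,2]$.

A \emph{test} is a family of at most $d$ pairs $(\lambda_i,K_i)$, where $0\leqslant\lambda_i\leqslant4$, each $K_i$ is a set of $O(1)$ items, and each item lies in $O(1)$ of the $K_i$. Its \emph{value} is $\Phi_t:=\sum_i\lambda_iw_t(K_i)$ and its \emph{target} is $\Phi^*:=\sum_i\lambda_i$. We use the following tests, for all $x\in V$, all steps $t$, all $1\leqslant k\leqslant L$, and all items $z$ other than frequent letters:
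\begin{enumerate}
\item[(T1)] $\lambda_c=\phi(x,c)$ and $K_c=\{c\}\cup xcB_t$, with target $d$;
\item[(T2)] $\lambda_c=\phi(x,c)f_0^z(xc)$ and $K_c=\{c,xc,z^{xc}\}$, with target $df_1^z(x)$;
\item[(T3)] $\lambda_c=\phi(x,c)f_k^z(xc)$ and $K_c=\{c,xc\}$, with target $df_{k+1}^z(x)$.
\end{enumerate}
In the first setting we also use:
\begin{enumerate}
\item[(T4)] $\lambda_c=1$ and $K_c=\{c\}\cup xc(B_{t-1}\cup g_{t-1}zB_t)$, where $z$ is a letter and $2\leqslant t\leqslant m+1$;
\item[(T5)] $\lambda_i=1$ and $K_i=\{y_i\}\cup xM_i$, for each of the given families.
\end{enumerate}

Put $\beta_t(z):=t/d$ for letters and $\beta_t(z):=\beta_t$ for vertices. Time $t$ is \emph{good} if:
\begin{enumerate}[(a)]
\item $w_t(z)\leqslant(1+d^{-0.001})/(1-\beta_t(z))$ for every item $z$;
\item $\Phi^*-d^{2/3}\leqslant\Phi_t\leqslant\Phi^*+d^{0.994}$ for every test, and $\Phi_t\leqslant\Phi^*+d^{2/3}$ for the tests (T2) and (T3).
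\end{enumerate}
Time $0$ is good. We stop at the first time that is not good, and we set all increments and summands belonging to later steps equal to zero.

Suppose that time $t-1$ is good. Letters have weight at most $2d^{0.01}$. Vertices have weight at most $2\log d$ in the first setting and at most $2d^{0.01}$ in the second. So every subset of a set $K_i$ above has weight at most $\Lambda:=d^{0.04}$. Also $Z_t\geqslant d-d^{2/3}$ by (T1), whence
\begin{equation}\label{eq:small}
p_t(z),\ r_t(z)=O(\Lambda/d)\qquad\text{and}\qquad|\Phi_t-\Phi_{t-1}|=O(\Lambda^2).
\end{equation}
For the last bound, note that $O(1)$ terms of $\Phi$ drop to zero, while the others are multiplied by $1+O(\Lambda/d)$. For $t\leqslant m+1$, we may replace $\Lambda$ by $\Lambda_0=(\log d)^{O(1)}$ in all of these bounds.

\subsection{Concentration}
To each test and each item we will attach at most $O(L)$ sequences of random variables of size $O(\Lambda^2)$. We compare each term with its conditional expectation one step before it is determined. By Azuma's inequality, with probability $1-\exp(-\Omega(d^{0.04}))$ the accumulated difference along such a sequence is $O(d^{0.6})$ over every time interval. In the second setting there are $d^{O(1)}$ sequences, so a union bound applies.

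In the first setting $G$ may be infinite, so more care is needed. Tests with target at most $1$ satisfy (b) whenever (a) holds, and we ignore them. The others fall into $d^{O(1)}$ classes of the form $(\lambda_i,K_i'\cup xM_i')$, where only $x\in G$ varies within a class. Indeed, when $z$ is a vertex, the class of (T2) or (T3) is determined by $k$ and $u=x^{-1}z$ (take $k=0$ for (T2)), and the target $d^2\mu_S^{*(k+2)}(u)$ exceeds $1$ for at most $d^2$ values of $u$.

Say that step $t$ \emph{touches} the vertices of $x_{t-1}SB_t$, and that $x_0$ is touched at the outset. An untouched vertex has weight $1$ and $r_t=0$. Until some vertex of $\bigcup_ixM_i'$ is touched, the test $(\lambda_i,K_i'\cup xM_i')$ has the same value as the test $(\lambda_i,K_i')$, which we also follow from time $0$. So we need only start the sequences of a vertex or a test when it is first touched. Each step starts $d^{O(1)}$ sequences, and we know which ones before the step is taken. A union bound therefore applies again.

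We assume from now on that all of these estimates hold, which has probability $1-o(1)$. Suppose that all times before $t$ are good. The next two claims show that time $t$ is good.

\begin{claim}
Condition (a) holds at time $t$.
\end{claim}

\begin{proof}
Fix an item $z$ with $w_t(z)\neq0$. Suppose that steps $i-1$ and $i$ are plain, and write $x=x_{i-2}$. We have $r_i(z)\leqslant f_0^z(x_{i-1})w_{i-1}(z^{x_{i-1}})/Z_i$. If $c_{i-1}=c$, then $w_{i-1}(z^{xc})$ is zero when $z^{xc}\in\{c,xc\}$, and is at most $(1+O(\Lambda/d))w_{i-2}(z^{xc})$ otherwise. So (T2) gives
\begin{align*}
\E[d\,r_i(z)\mid\cF_{i-2}]&\leqslant\frac{1+O(d^{-1/3})}{d}\sum_c\phi(x,c)f_0^z(xc)\,w_{i-2}(\{c,xc,z^{xc}\})\\
&\leqslant f_1^z(x_{i-2})+O(d^{-1/3}).
\end{align*}
Similarly, for a plain step $i$, the test (T3) gives
$$\E[f_k^z(x_i)\mid\cF_{i-1}]\leqslant f_{k+1}^z(x_{i-1})+O(d^{-1/3}).$$
Let $F_k$ be the sum of $f_k^z(x_i)$ over those $m\leqslant i<t$ for which the sequences of $z$ have started. At most one step after step $m$ is not plain. Concentration therefore gives $\sum_{m+1<i\leqslant t}d\,r_i(z)\leqslant F_1+O(d^{2/3})$ and $F_k\leqslant F_{k+1}+O(d^{2/3})$. Writing $\bar f^z:=\frac1L\sum_{k=1}^Lf_k^z$, we obtain
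\begin{equation}\label{eq:late}
\sum_{m+1<i\leqslant t}r_i(z)\leqslant\frac1d\sum_{m\leqslant i<t}\bar f^z(x_i)+O(d^{-0.2}).
\end{equation}

In the second setting, $f_{k+1}^z$ is obtained from $f_k^z$ by applying a doubly stochastic matrix on $V$ whose rows are within $o(1)$ of uniform in $\ell^1$. As $f_0^z$ has mean $1$, we get $|f_k^z-1|\leqslant2^{-k}$ and $\bar f^z\leqslant1+1/L$. Thus $\sum_{i\leqslant t}r_i(z)\leqslant t/d+O(d^{-0.12})$.

In the first setting, if $z$ is a vertex, then $\bar f^z(x)=d\,\nu_S(x^{-1}z)$. The first $m+1$ steps contribute $O(m\Lambda_0/d)$, so \eqref{eq:late} gives $\sum_{i\leqslant t}r_i(z)\leqslant\beta_t+O(d^{-0.006})$.

If instead $z$ is a letter, then $\bar f^z\equiv1$. For $2\leqslant i\leqslant m+1$ we have $r_i(z)\leqslant w_{i-1}(x_{i-1}zB_i)/Z_i$. The computation above, with (T4) in place of (T2), gives $\E[d\,r_i(z)\mid\cF_{i-2}]\leqslant1+O(d^{-0.006})$. These errors add up to $O(md^{-0.006})$, so $\sum_{i\leqslant t}r_i(z)\leqslant t/d+O(d^{-0.013})$.

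In every case the error is $O(d^{-0.003}(1-\beta_t(z)))$, and (a) follows from \eqref{eq:clock}.
\end{proof}

\begin{claim}
Condition (b) holds at time $t$.
\end{claim}

\begin{proof}
Let $p_i(z,z')$ be the probability, given $\cF_{i-1}$, that both $z$ and $z'$ lie in $E_i(c_i)$. For a set $K$ of items,
$$\E[w_i(K)\mid\cF_{i-1}]=w_{i-1}(K)\,\frac{\PP(E_i(c_i)\cap K=\emptyset\mid\cF_{i-1})}{\prod_{z\in K}(1-p_i(z))}.$$
The Bonferroni inequalities and \eqref{eq:small} give
$$-O(\Lambda^3/d)\leqslant\E[\Phi_i-\Phi_{i-1}\mid\cF_{i-1}]\leqslant O(\Lambda^3/d+D_i),$$
where
$$D_i:=\sum_\ell w_{i-1}(K_\ell)\sum_{\{z,z'\}\subseteq K_\ell}p_i(z,z')=O(\Lambda^2).$$
Since $\Phi_0=\Phi^*-O(d^{1/2})$, concentration gives
$$\Phi^*-O(d^{0.6})\leqslant\Phi_t\leqslant\Phi^*+O\Big(d^{0.6}+\sum_{i\leqslant t}D_i\Big).$$

At a plain step, $p_i(z,z')$ vanishes unless the pair consists of a letter $c$ and the vertex $x_{i-1}c$. The vertices $x_i$ are distinct, so for each pair this happens at most once. Plain steps therefore contribute $O(\Lambda^2)$ to $\sum_iD_i$. The other steps contribute $O(m\Lambda_0^2+\Lambda^2)=o(d^{0.994})$. This proves the bounds required of all tests.

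For (T2) and (T3) we bound the contribution of the non-plain steps more carefully. Two letters are never used in the same step. A letter $c$ and a vertex $y$ can be used together at step $i$ only if $x_{i-1}\in yB_i^{-1}c^{-1}$, which has probability $O(\Lambda/d)$ given $\cF_{i-2}$. So the part of $D_i$ coming from such pairs has conditional expectation $O(\Lambda^3/d)$ given $\cF_{i-2}$, and by concentration it sums to $O(d^{0.6})$. Two vertices occur in one $K_\ell$ only in (T2) with $z$ a letter. Their quotient $z$ is not frequent, so they can be used together in at most $d^{1/2}$ steps. Such pairs contribute $O(d^{1/2}\Lambda^2)$. Thus $\sum_iD_i=O(d^{0.6})$.
\end{proof}

\begin{proof}[Proof of Propositions \ref{prop:walk} and \ref{prop:densewalk}]
With probability $1-o(1)$, all times up to $T$ are good. Along such a run, the choice made at a plain step $t+1$ has probability at most $(1+o(1))/((d-t)(1-\beta_t))$. There are at most $m+1$ other steps, and $d^{m+1}=e^{o(d)}$. So the number of such runs is at least \eqref{eq:runs}. In the first setting, the required property follows from (a) and the lower bound for (T5) at time $T$.
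\end{proof}

\section{Absorbing the leftover letters}\label{sec:absorb}
The following lemma is due to Montgomery \cite[Lemma 10.7]{montgomery}. He states the case $s=h$, and the general case follows by deleting vertices of $Z$.

\begin{lemma}\label{lem:template}
For all large $h$ and all $0\leqslant s\leqslant h$, there is a bipartite graph of maximum degree at most $100$ with parts $[3h]$ and $Y\sqcup Z$, where $|Y|=2h$ and $|Z|=h+s$, such that for every $Z'\subseteq Z$ of size $h$ there is a perfect matching between $[3h]$ and $Y\cup Z'$.
\end{lemma}

For a word $\tau$ of length $j$ and letters $u,u'$, put
$$M_\tau(u,u'):=\{\tau_{[1]},\ldots,\tau_{[j-1]},\ \tau_{[j-1]}u,\ \tau_{[j-1]}uu'\}.$$
These are the vertices reached from $\id$ when we read $\tau$ with its last letter replaced by $u,u'$. Such a move uses up two leftover letters and creates one new one. The next lemma iterates it.

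\begin{lemma}\label{lem:finish}
Let $\cZ$ be a $g$-family of length $j\leqslant J$, and let $R\subseteq G$. Suppose that for all $x\in G$ and $u,u'\in A$, at least $n^{0.991}$ words $\tau\in\cZ$ satisfy
\begin{equation}\label{eq:available}
\{(\tau^*)^{-1}\}\cup xM_\tau(u,u')\subseteq R.
\end{equation}
Let $y\in G\setminus R$, and let $u_0,\ldots,u_s\in A$ be distinct letters not occurring in $\cZ$, where $2\leqslant s=O(n^{0.99})$. Then there are a letter $a$ and a word $W$ such that:
\begin{enumerate}[(i)]
\item the word $aW$ is an ordering of $u_0,\ldots,u_s$ together with the letters of exactly $s$ words of $\cZ$;
\item $a^{-1}$ and the vertices reached by reading $W$ from $y$ lie in $R$ and are distinct, except that $a^{-1}$ may equal the last of these vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Relabel so that $u_1u_0\neq\id$. We choose $\tau_1,\ldots,\tau_s\in\cZ$ in turn. Put $v_1:=u_0$ and $v_{i+1}:=\tau_i^*$. The $i$-th piece of $W$ is $\tau_i$ with its last letter replaced by $u_i,v_i$, and $a:=\tau_s^*$.

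Say that $\tau$ \emph{clashes} at $x$ if $(\tau^*)^{-1}\in x\{\tau_{[1]},\ldots,\tau_{[j-1]},\tau_{[j-1]}u_s\}$. Each word clashes at no more than $j$ vertices. So the set $X$ of vertices at which more than $n^{1/2}$ words clash has size at most $jn^{1/2}$.

At stage $i$, let $x$ be the current vertex. Among the words satisfying \eqref{eq:available} with $(u,u')=(u_i,v_i)$, we choose an unused word $\tau$ such that:
\begin{itemize}
\item no vertex on the left side of \eqref{eq:available} was visited at an earlier stage;
\item the $j+1$ elements listed in $M_\tau(u_i,v_i)$ are distinct;
\item if $i<s$, then $u_{i+1}\tau^*\neq\id$ and the new endpoint is not in $X$;
\item if $i=s$, then $\tau$ does not clash at $x$.
\end{itemize}
Each vertex on the left side of \eqref{eq:available} is an injective function of $\tau$, so the first and third conditions exclude $O(s+n^{1/2})$ words. Since $u_i,v_i,u_iv_i\neq\id$, the second fails only if $\tau_I\in\{u_i^{-1},(u_iv_i)^{-1}\}$ for a proper nonempty interval $I$, which excludes $O(1)$ words. The fourth excludes at most $n^{1/2}$ words, because $x\notin X$. So a choice is always available.
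\end{proof}

If $P$ is a rainbow path from $\id$ to $y$ that avoids the vertices in (ii) and uses exactly the remaining letters of $A$, then reading $aPW$ from $a^{-1}$ shows that $aPW$ is a two-sided valid ordering.

\begin{proposition}\label{prop:sparse}
If the subgroup generated by $A$ has more than $(1+3/\log n)n$ elements, then $A$ has at least $n!\,e^{-n-o(n)}$ two-sided valid orderings. If moreover $G=\F_p$, then it has at least $n!\,e^{-\psi(n/p)n-o(n)}$.
\end{proposition}

\begin{proof}
Put $h:=\lceil n^{0.992}\rceil$ and $s:=\lceil2n^{0.99}\rceil$. By Theorem \ref{thm:structure}, we may assume that there is a $g$-family of length $j\leqslant J$ with $3h+s+1$ words. Let $S_0$ be the set of letters of $A$ outside these words, and put $d_0:=|S_0|=n-O(h)$.

\emph{Case 1:} $\|\nu_{S_0}\|_\infty\leqslant(1-1/\log d_0)/d_0$. Put $S:=S_0$, and discard any one word of the family.

\emph{Case 2:} otherwise. Lemma \ref{lem:escape} gives a subgroup $H$ with $|S_0\setminus H|\leqslant2n^{0.96}$ and $|H|\leqslant(1+3/\log n)n$. By hypothesis there is some $a_0\in A\setminus H$. Put $S:=S_0\cap H$, and discard the word containing $a_0$, or any word if none contains it. This case cannot occur when $G=\F_p$.

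Write $d:=|S|$. Identify the remaining words with $Y\sqcup Z$ in Lemma \ref{lem:template}, and let $\cZ$ be the set of words in $Z$. For $t\in[3h]$, put
$$B_t:=\{\id\}\cup\{\tau_{[i]}:\tau\text{ is adjacent to }t,\ i\in[j]\},\qquad g_t:=g.$$
In Case 2, give step $t_0:=\lfloor d/2\rfloor$ the pattern $\{\id,a_0\}$ and the exit $a_0$. All other steps are plain. Let
$$T:=n-j(3h+s)-(s+1)-\kappa,$$
where $\kappa=0$ in Case 1 and $\kappa=1$ in Case 2. Then $T=n-O(h)$ and $d-T\geqslant s-j-2n^{0.96}\geqslant d^{0.99}$.

In Case 1, the hypothesis of Proposition \ref{prop:walk} holds with $\beta_t:=t\|\nu_S\|_\infty$. In Case 2, the vertices $x_i$ with $3h\leqslant i<t_0$ lie in one left coset of $H$, and those with $i\geqslant t_0$ lie in another. As $\nu_S$ is supported on $H$, we may take $\beta_t:=\min(t/d,2/3)$. Apply Proposition \ref{prop:walk} with the $n^2$ families $((\tau^*)^{-1},M_\tau(u,u'))_{\tau\in\cZ}$, where $u,u'\in A$.

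Fix one of the resulting runs, and let $R$ be its set of unoccupied vertices. Since $|\cZ|\geqslant n^{0.992}$, the hypothesis \eqref{eq:available} holds for at least $n^{0.991}$ words. Exactly $s+1$ letters of $A$ remain after removing the letters of the $3h+s$ words, the letters $c_t$, and (in Case 2) the letter $a_0$. Apply Lemma \ref{lem:finish} to them with $y=x_T$, obtaining $a$ and $W$.

This leaves $h$ words of $\cZ$. By Lemma \ref{lem:template}, these words and the words of $Y$ can be matched to $[3h]$. In the sequence $c_1,\ldots,c_T$, insert after each $c_t$ with $t\leqslant3h$ the word matched to $t$. In Case 2, also insert $a_0$ after $c_{t_0}$. The word inserted after $c_t$ leads from $x_{t-1}c_t$ to $x_t$ through distinct vertices of $x_{t-1}c_tB_t$. We thus obtain a rainbow path $P$ from $\id$ to $x_T$ that avoids $R$, and $aPW$ is a two-sided valid ordering of $A$.

Different runs give different orderings, because the letters $c_t$ occupy fixed positions. We have $\prod_{t<T}(d-t)\geqslant T!=n!\,e^{-o(n)}$. If $\beta_t\leqslant\lambda t/d$ with $\lambda\leqslant1$, then $\prod_{t<T}(1-\beta_t)\geqslant e^{-\psi(\lambda)d}$. We can always take $\lambda=1$. In $\F_p$, Lemma \ref{lem:escape} lets us take $\lambda=\min(1,n/p+o(1))$. The result now follows from \eqref{eq:runs}.
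\end{proof}

\section{Sets that nearly fill a group}\label{sec:dense}
The next proposition, applied to the group generated by $A$, covers the sets excluded from Proposition \ref{prop:sparse}.

\begin{proposition}\label{prop:dense}
If $G$ has order $N\leqslant(1+3/\log n)n$, then $A$ has at least $n!\,e^{-n-o(n)}$ two-sided valid orderings.
\end{proposition}

By averaging, some $g\neq\id$ has at most one square root. Fix such a $g$, and put $\iota(a):=a^{-1}g$. Call $a$ \emph{eligible} if $a$ and $\iota(a)$ are distinct elements of $A$, and in that case call the word $(a,\iota(a))$ a \emph{pair}. All but $o(N)$ elements are eligible, and any set of disjoint pairs is a $g$-family.

A \emph{link} from $x$ to $y$ is a triple $(a_1,a_2,a_3)\in G^3$ with $xa_1a_2a_3=y$. Its \emph{inner vertices} are $xa_1$ and $xa_1a_2$. In a uniformly random link, any two letters are independent and uniform, and so are the two inner vertices.

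\begin{lemma}\label{lem:flexible}
There are a set $R\subseteq G\setminus\{\id\}$ and a set $\cZ$ of disjoint pairs, both of size $O(N^{0.999})$, such that:
\begin{enumerate}[(i)]
\item for all $x,y\in G$, there are $\Omega(N^{0.995})$ links from $x$ to $y$, with no letter or inner vertex repeated, whose letters are first letters of pairs in $\cZ$ and whose inner vertices lie in $R$;
\item for all $x\in G$ and $u,u'\in A$, the inclusion \eqref{eq:available} holds for $\Omega(N^{0.995})$ pairs $\tau\in\cZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form $Q\subseteq G$ and $R\subseteq G\setminus\{\id\}$ by including each element independently with probability $q:=N^{-0.001}$. Put $\Gamma(a):=\{\iota^{-1}(a),a,\iota(a)\}$. Let $\cZ$ consist of the pairs $(a,\iota(a))$ with $\Gamma(a)\cap Q=\{a\}$. These pairs are disjoint.

For (i), by repeatedly sampling random links we find $\Omega(N)$ links with eligible letters such that all the sets $\Gamma(a_i)$ are disjoint and all the inner vertices are distinct and different from $\id$. For (ii), each eligible $a$ involves $\Gamma(a)$ and at most four vertices, and each element is involved for $O(1)$ values of $a$. So there are $\Omega(N)$ values of $a$ whose sets $\Gamma(a)$ are disjoint and whose vertex sets are disjoint and avoid $\id$. In both cases the candidates succeed independently, each with probability $\Omega(q^5)$. The Chernoff bound and a union bound finish the proof.
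\end{proof}

\begin{lemma}\label{lem:absorber}
Let $s=O(N^{0.99})$. There are a set $U\subseteq G\setminus R$, a vertex $x_0\in U$, and a set $C\subseteq A$ of letters not occurring in $\cZ$, with $|U|,|C|=O(N^{0.999})$, such that the following holds. Whenever $\cZ'\subseteq\cZ$ omits exactly $s$ pairs and $R'\subseteq R$ omits exactly $2s$ vertices, there is a rainbow path from $\id$ to $x_0$ whose vertex set is $U\cup R'$ and whose letters are exactly those of $C$ and $\cZ'$.
\end{lemma}

\begin{proof}
A \emph{slot} is an ordered pair of vertices, to be joined by a path. A \emph{gadget} consists of some slots, some \emph{private} vertices (including the ends of the slots), and some private letters. A \emph{state} of the gadget joins all of its slots by disjoint paths, and uses each private vertex and letter exactly once. We describe three gadgets, with $r\leqslant100$.

A \emph{switch} for distinct vertices $v,v'$ has the slots $(va^{-1},vb)$ and $(v'a^{-1},v'b)$ and the private letters $a,b,ab$. We join one slot by the word $(a,b)$ and the other by the letter $ab$. So there are two states, one passing through $v$ and the other through $v'$.

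A \emph{pair selector} for disjoint pairs $(a_1,b_1),\ldots,(a_r,b_r)$ has a slot $(y,yg)$, the private vertices $ya_1,\ldots,ya_r$, and a switch for $ya_k,ya_{k+1}$ for each $k<r$. In state $i$, we join the slot by $(a_i,b_i)$. The $k$-th switch covers $ya_k$ if $k<i$, and $ya_{k+1}$ otherwise. Apart from private items, this state uses only the letters $a_i,b_i$.

A \emph{vertex selector} for distinct vertices $v_1,\ldots,v_r$ has the slots $(v_ia^{-1},v_ib)$ for $i\leqslant r$ and the private letters $a,b$. For each $k<r$, it also has the private letters $a_k$ and $b_k:=a_k^{-1}ab$, the private vertices $v_ka^{-1}a_k$ and $v_{k+1}a^{-1}a_k$, and a switch for these two vertices. In state $i$, we join slot $i$ by $(a,b)$. We use $(a_k,b_k)$ in slot $k$ if $k<i$, and in slot $k+1$ otherwise. This covers one vertex of the $k$-th switch, and the switch covers the other. Apart from private items, this state uses only the vertex $v_i$.

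Choose the free parameters of a gadget independently and uniformly from $G$, adding its switches afterwards. These parameters are $a,b$ for a switch, $y$ for a pair selector, and $a,b,a_1,\ldots,a_{r-1}$ for a vertex selector. Every new letter and vertex is then uniformly distributed. Any two new letters, and any two new vertices, are either independent or always distinct. So each gadget can be built with distinct private items that avoid any $o(N)$ forbidden letters and vertices. The same is true of links.

Now reserve $\id$, $R$ and the letters of $\cZ$, and forbid the letters outside $A$. Apply Lemma \ref{lem:template} with $Z=\cZ$ and $h=|\cZ|-s$, taking $Y$ to be a set of new disjoint pairs. For each $t\in[3h]$, build a pair selector for the neighbours of $t$. Apply the lemma again with $Z=R$ and $h=|R|-2s$, taking $Y$ to be a set of new vertices, and build the corresponding vertex selectors. (Lemma \ref{lem:flexible} gives $|\cZ|,|R|\gg N^{0.995}$, so both applications are legitimate.) Finally, use new links to join $\id$ to the first slot and each slot to the next, and let $x_0$ be the end of the last slot.

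Only $O(N^{0.999})$ items are used, so the construction can be carried out greedily. Let $U$ consist of $\id$ and the new vertices, and let $C$ consist of the new letters. Given $\cZ'$ and $R'$, the two perfect matchings determine the states of the selectors and hence the required path.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
Put $\ell:=\lceil N^{0.99}\rceil$, and apply Lemma \ref{lem:absorber} with $s:=7\ell-1$. Let $S$ be the set of letters of $A$ outside $C$ and $\cZ$, and put $d:=|S|=n-O(n^{0.999})$. Counting the vertices and letters of the path in that lemma gives $|U|+|R|=|C|+2|\cZ|+1=n-d+1$. As $N\geqslant n+1$, there is a set $V'$ of $d$ vertices outside $U\cup R$.

Apply Proposition \ref{prop:densewalk} with $T:=d-\ell$, where $V$ consists of $x_0$ and $d-1$ vertices of $V'$. It gives $n!\,e^{-n-o(n)}$ rainbow paths from $x_0$. Each of them misses $\ell$ letters of $S$ and $\ell$ vertices of $V'$. Fix one such path.

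Extend it through the $\ell$ missing vertices in turn, using links from Lemma \ref{lem:flexible}(i) with no letter or inner vertex repeated. This uses $2\ell$ vertices of $R$ and the first letters of $3\ell$ pairs. The second letters of these pairs and the missing letters of $S$ make $4\ell$ leftover letters.

Each used vertex or pair destroys $O(1)$ of the options in Lemma \ref{lem:flexible}(ii). So Lemma \ref{lem:finish} applies to the unused parts of $\cZ$ and $R$. It places the leftover letters using $4\ell-1$ more pairs and at most $3(4\ell-1)+1$ more vertices of $R$. In total we have used exactly $s$ pairs and at most $14\ell-2=2s$ vertices of $R$. Lemma \ref{lem:absorber} now supplies a path from $\id$ to $x_0$ that uses all the remaining letters and avoids all the other vertices used. This completes a two-sided valid ordering of $A$. The path from $\id$ to $x_0$ has a fixed length, so different paths from Proposition \ref{prop:densewalk} give different orderings.
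\end{proof}

Propositions \ref{prop:sparse} and \ref{prop:dense} prove Theorem \ref{thm:count}(i), and hence Theorem \ref{thm:main}. They also prove the lower bound in Theorem \ref{thm:count}(ii), since $\psi(n/p)=1-o(1)$ when $p\leqslant(1+3/\log n)n$.

\section{Sets with few orderings}\label{sec:upper}
It remains to prove the upper bound in Theorem \ref{thm:count}(ii). We use the entropy argument of Glebov and Luria \cite{GL}.

If $n<p^{0.9}$, then $\psi(n/p)=o(1)$ and the trivial bound $n!$ suffices. Otherwise, choose an $n$-element set $A\subseteq\F_p\setminus\{0\}$ with $|\sum_{a\in A}e^{2\pi ira/p}|=O(\sqrt{p\log p})$ for all $r\neq0$. By Hoeffding's inequality, a random set has this property with high probability. For any $n$-element sets $X,Y\subseteq\F_p$, Fourier inversion and Parseval's identity show that the number of $(x,y)\in X\times Y$ with $y-x\in A$ is
$$n^3/p+O(n\sqrt{p\log p})=(1+o(1))n^3/p.$$

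Consider a two-sided valid ordering with partial sums $0=v_0,v_1,\ldots,v_n$. There are at most $\binom pn$ choices for $X:=\{v_0,\ldots,v_{n-1}\}$, and $X$ determines $Y:=\{v_1,\ldots,v_n\}$ because $v_n$ is the sum of $A$. The ordering is determined by the bijection $f\colon X\to Y$ with $f(v_i)=v_{i+1}$. The differences $f(x)-x$ run through $A$ exactly once.

Fix $X$, and let $f$ be uniformly distributed on the bijections that arise. Let $D_x$ be the number of $y\in Y$ with $y-x\in A$, so that the average of the $D_x$ is $D=(1+o(1))n^2/p$. Give each $x\in X$ an independent uniform label in $[0,1]$, and reveal the values $f(x)$ in decreasing order of label. A candidate $y\neq f(x)$ is ruled out at the turn of $x$ unless both $f^{-1}(y)$ and the point using the difference $y-x$ come later. These are two distinct points other than $x$. So, given $f$ and the label $u$ of $x$, the expected number of remaining candidates is at most $1+D_xu^2$. By the chain rule and Jensen's inequality, the entropy of $f$ is at most
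$$\sum_{x\in X}\int_0^1\log(1+D_xu^2)\,du\leqslant n\int_0^1\log(1+Du^2)\,du=n(\log D-2+o(1)).$$
The number of two-sided valid orderings of $A$ is therefore at most
$$\binom pn\Big(\frac{n^2}{e^2p}\Big)^ne^{o(n)}=n!\,e^{o(n)}\prod_{i<n}\Big(1-\frac ip\Big)=n!\,e^{-\psi(n/p)n+o(n)}.$$
This completes the proof of Theorem \ref{thm:count}.

\section{Remarks and open problems}\label{sec:remarks}
\begin{itemize}
\item The constant $n_0$ is effective but enormous. Sets of size at most $20$ in abelian groups are known to have two-sided valid orderings \cite{CDFV}. The sizes between $21$ and $n_0$ are all that remains of Conjecture \ref{conj:main}, and our method does not reach them.
\item When $n=o(p)$, Theorem \ref{thm:count} says only that a proportion $e^{-o(n)}$ of the orderings are two-sided valid. It would be interesting to find the true order of the exponent.
\item It is asked in \cite{BFMPY} whether every $d$-regular digraph that is properly edge-coloured with $d$ colours has a rainbow path of length $d-1$. Our absorbers rely on two words with the same product being interchangeable at every vertex, so a new idea is needed for this more general problem.
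\end{itemize}

\end{document}
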